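\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{parskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem*}{Remark}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Frag}{\operatorname{Frag}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}

\title[Entropy and conjugation-invariant norms]
{Topological entropy bounds all conjugation-invariant norms of surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{diffeomorphism groups of surfaces, topological entropy, fragmentation, autonomous norm, commutator length, quasimorphisms}

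\begin{abstract}
We show that a smooth diffeomorphism of a closed orientable surface which is isotopic to the identity and has topological entropy $h$ is a product of at most $C(1+h)$ diffeomorphisms supported in discs, where $C$ depends only on the genus. Hence the autonomous, entropy and fragmentation norms on $\Diff_0(\Sigma)$ are equivalent, and every homogeneous quasimorphism on this group is Lipschitz with respect to the entropy. This settles for $\Diff_0(\Sigma)$ two questions that were raised for Hamiltonian diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\G=\Diff_0(\Sigma)$ be the group of $C^\infty$ diffeomorphisms of a closed connected oriented surface $\Sigma$ of genus $g$ that are isotopic to the identity. Every element of $\G$ is a product of commutators, a product of time-one maps of flows, and a product of diffeomorphisms supported in discs. On the sphere the number of factors can be bounded once and for all \cite{BIP}. Bowden, Hensel and Webb \cite{BHW} discovered that this fails whenever $g\geq1$. Their examples, which are built from point-pushing pseudo-Anosov maps, are chaotic. In this paper we prove that this is unavoidable: the number of factors is bounded by a linear function of the topological entropy.

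The problem comes from the comparison of two word norms, the autonomous norm and the entropy norm. The latter is generated by the diffeomorphisms of zero entropy. It was introduced for area-preserving maps by Brandenbursky and Marcinkowski \cite{BM}, and studied without an invariant area by Brandenbursky and Kabiraj \cite{BKa}. Brandenbursky and Khanevsky \cite[Section 5]{BKh} asked whether these norms are equivalent on the group of Hamiltonian diffeomorphisms. This amounts to asking whether a map of zero entropy is a product of a bounded number of autonomous ones. Brandenbursky \cite[Questions 1 and 2]{Br} repeats this question, and asks also whether a homogeneous quasimorphism can vanish on autonomous maps without vanishing on all maps of zero entropy. We answer both questions for the group $\G$ in every genus. We do not settle their original Hamiltonian versions.

The earlier entropy estimates known to us concern particular invariants: Gambaudo--Ghys quasimorphisms in \cite{BM,Br}, and translation lengths in \cite{BCW}. Such invariants see only the asymptotics of the powers of a map, so bounding them does not yield a factorization. Factorizations were constructed by Militon \cite{Mi}, with length controlled by displacement in the universal cover. Displacement, however, is already unbounded on time-one maps of flows.

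Our method is to measure lengths in a way adapted to the given diffeomorphism $f$. Yomdin's theorem provides a length structure in which $f$ is Lipschitz with constant $e^{\htop(f)+1}$. We have no control on the geometry of this structure. Nevertheless, we show that two graphs made of boundedly many almost shortest paths can always be put in bounded position relative to each other, by a move supported in disjoint discs and annuli. Interpolating between the length structure and its pull-back by $f$, we write $f$ as a product of about $\htop(f)$ such moves. These moves need not be isotopic to the identity. We account for this by extending the fragmentation norm, up to a bounded error, to all mapping classes.

Weighted sums along orbits are the usual way of building adapted metrics, cf. \cite{Fa}. Our graphs come from the shortest-path tree construction of Erickson and Whittlesey \cite{EW}. The use of Yomdin's theorem together with a contractible fixed point and words in powers of Dehn twists also appears in \cite{Br}, at the level of mapping classes.

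\subsection{Preliminaries}

\subsubsection{Conjugation-invariant norms}
A diffeomorphism is \emph{autonomous} if it is the time-one map of a smooth vector field. We denote by
\[
\|\cdot\|_{\Frag},\qquad \|\cdot\|_{\Aut},\qquad \|\cdot\|_{\Ent},\qquad \cl
\]
the word norms on $\G$ generated, respectively, by the elements supported in embedded discs, the autonomous elements, the elements of zero entropy, and the commutators. These sets are invariant under conjugation, and they generate $\G$ because $\G$ is simple \cite{Th}.

We need the following results of Burago, Ivanov and Polterovich \cite{BIP}. Every conjugation-invariant norm is bounded on $\Diff_0(S^2)$, and on the identity component of the group of compactly supported diffeomorphisms of an open disc or an open annulus. In particular, every conjugation-invariant norm on $\G$ is at most a constant multiple of $\|\cdot\|_{\Frag}$.

\subsubsection{Topological entropy}
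The entropy $\htop$ is invariant under conjugation and satisfies $\htop(f^n)=|n|\htop(f)$. It vanishes on autonomous diffeomorphisms of surfaces \cite{You}. Fix a Riemannian metric on $\Sigma$ and write $|\sigma|$ for the length of a path $\sigma$. We use Yomdin's theorem \cite{Yo} in its uniform form, see also \cite[Theorem 2.1]{Za}: if $\mathcal C$ is a $C^\infty$-bounded family of smooth paths $[0,1]\to\Sigma$, then
\begin{equation}\label{eq:yomdin}
\limsup_{n\to\infty}\frac1n\log\sup_{\sigma\in\mathcal C}|f^n\sigma|\leq\htop(f).
\end{equation}

\subsubsection{Quasimorphisms}
A homogeneous quasimorphism is a function $\Phi\colon\G\to\mathbf R$ with $\Phi(f^n)=n\Phi(f)$ for all $n\in\mathbf Z$, whose defect
\[
D_\Phi=\sup_{f,f'}|\Phi(ff')-\Phi(f)-\Phi(f')|
\]
is finite. It satisfies $|\Phi(f)|\leq2D_\Phi\cl(f)$. The stable commutator length is $\scl(f)=\lim\cl(f^n)/n$. See \cite{Ca} for these notions.

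\subsection{Main results}

All our results follow from one estimate.

\begin{mainthm}\label{T:main}
There is a constant $C$, depending only on $g$, such that every $f\in\G$ satisfies
\[
\|f\|_{\Frag}\leq C\,\bigl(1+\htop(f)\bigr).
\]
Consequently the same holds for every conjugation-invariant norm on $\G$, with a constant depending on the norm.
\end{mainthm}

In particular, a diffeomorphism of zero entropy is a product of a uniformly bounded number of autonomous diffeomorphisms, and of a uniformly bounded number of commutators.

\begin{cor}\label{C:norms}
The autonomous, entropy and fragmentation norms on $\G$ are bi-Lipschitz equivalent.
\end{cor}

\begin{proof}
We have $\|f\|_{\Ent}\leq\|f\|_{\Aut}$ by \cite{You}, and $\|f\|_{\Aut}\leq C'\|f\|_{\Frag}$ for some $C'$ by \cite{BIP}. Theorem~\ref{T:main}, applied to each factor of zero entropy, gives $\|f\|_{\Frag}\leq C\|f\|_{\Ent}$.
\end{proof}

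\begin{cor}\label{C:qm}
There is a constant $C$, depending only on $g$, such that for every $f\in\G$ and every homogeneous quasimorphism $\Phi$ on $\G$,
\[
\scl(f)\leq C\,\htop(f)\qquad\text{and}\qquad|\Phi(f)|\leq2C\,D_\Phi\,\htop(f).
\]
\end{cor}

\begin{proof}
By Theorem~\ref{T:main}, $\cl(f^n)\leq C(1+n\htop(f))$. Also $n|\Phi(f)|\leq2D_\Phi\cl(f^n)$. Divide by $n$ and let $n\to\infty$.
\end{proof}

\begin{rem*}
For $g\geq1$ the linear dependence on the entropy is optimal. By \cite{BHW} there are $\Phi$ and $f$ with $\Phi(f)\neq0$. Then $\|f^n\|_{\Frag}$, $\cl(f^n)$ and $\htop(f^n)$ all grow linearly in $n$. There is no reverse inequality, since a map supported in a disc can have arbitrarily large entropy.
\end{rem*}

\begin{rem*}
Our factorization does not preserve area. The Hamiltonian problem has an additional difficulty: there the autonomous norm is unbounded already on maps of a disc \cite{BKe}.
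\end{rem*}

\section{Proof of the main estimate}

The case of the sphere is contained in \cite{BIP}, so let $g\geq1$. We first develop the tools for bounding norms, which do not involve $f$. We then construct the graphs adapted to $f$ and compare them. The letter $C$ denotes constants depending only on $g$, which may change from line to line. We refer to \cite{FM} for standard facts on arcs, curves and mapping classes.

\subsection{Fragmentation of homeomorphisms}

Fix a point $p\in\Sigma$. Put $P=\{p\}$ if $g\geq2$, and $P=\emptyset$ if $g=1$. Let $\HH$ be the group of orientation-preserving homeomorphisms of $\Sigma$ fixing $P$. Let $\HH_0$ be the normal subgroup of those isotopic to the identity relative to $P$.

For a homeomorphism $h$ isotopic to the identity, let $\nu(h)$ be the least number of homeomorphisms supported in discs whose product is $h$. The factors are not required to fix $P$. The norm $\nu$ is invariant under conjugation by all homeomorphisms. Note that a finite union of disjoint closed discs is contained in a single disc.

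By a \emph{graph} we mean a finite $1$-complex embedded in $\Sigma$ which has $P$ among its vertices. It is \emph{cellular} if its complementary components, called faces, are open discs. It is a \emph{spine} if it is cellular with one face. A connected graph containing a spine is cellular.

We use two known facts. First, every homeomorphism, respectively diffeomorphism, in some $C^0$-neighborhood of the identity is a product of at most $C$ homeomorphisms, respectively diffeomorphisms, supported in discs; see \cite{EK} and \cite[Appendix A]{BHW}. Second, a homeomorphism supported in a closed disc or annulus is a uniform limit of diffeomorphisms supported in a slightly larger one \cite{Mu}.

\begin{lem}\label{L:nu}
\begin{enumerate}
\item[(a)] If $h$ is a uniform limit of homeomorphisms $h_j$ with $\nu(h_j)\leq m$, then $\nu(h)\leq m+C$.
\item[(b)] $\|f\|_{\Frag}\leq\nu(f)+C$ for all $f\in\G$.
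\item[(c)] If $h\in\HH$ preserves every vertex, oriented edge and face of a cellular graph, then $h\in\HH_0$ and $\nu(h)\leq C$.
\item[(d)] For each closed annulus $A\subset\Sigma$, the norm $\nu$ is bounded on the homeomorphisms supported in $A$ and isotopic to the identity in $A$ relative to $\partial A$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from the first fact. For (b), replace the factors of $f$ by $C^0$-close diffeomorphisms supported in discs. Their product differs from $f$ by a $C^0$-small diffeomorphism, to which the first fact applies.

For (c), surround each edge by a thin lens pinched at its endpoints, so that the lenses have disjoint interiors. Extend the restriction of $h$ to the graph to a homeomorphism $u$ supported in the lenses. Then $u^{-1}h$ fixes the graph pointwise. Apply the Alexander trick to $u$ in each lens and to $u^{-1}h$ in each face. It shows that both maps lie in $\HH_0$, and that both are uniform limits of homeomorphisms supported in finite unions of disjoint closed discs. Now use (a).

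For (d), approximate by diffeomorphisms compactly supported in a slightly larger open annulus, and isotopic to the identity there. The norm $\nu$ is bounded on these by \cite{BIP}, and (a) applies.
\end{proof}

\subsection{Extending the norm to all mapping classes}

Fix a complete hyperbolic metric of finite area on $\Sigma\setminus\{p\}$, and an ideal triangulation $T$ by geodesics. We view $T$ as a cellular graph with the single vertex $p$. Call $F\in\HH$ \emph{geodesic} if $F(p)=p$ and the edges of $F(T)$ are geodesics. Every $F\in\HH$ can be made geodesic by an isotopy relative to $P$, so we may define
\[
N(F)=\min\{\nu(h)\ :\ h\in\HH_0,\ hF\text{ is geodesic}\}.
\]

\begin{lem}\label{L:bigons}
Let $F\in\HH$ fix $p$. Suppose that each edge of $F(T)$ either is an edge of $T$, or meets $T\setminus\{p\}$ in finitely many points, at which it crosses $T$. Suppose that the total number of crossings exceeds by $e$ the least number possible in the isotopy class of $F(T)$ relative to $p$. Then $N(F)\leq C(1+e)$.
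\end{lem}

\begin{proof}
Remove innermost bigons between $F(T)$ and $T$ one at a time, allowing corners at $p$. If at most one corner is at $p$, the removal lowers the number of crossings, so this happens at most $e$ times. If both corners are at $p$, we move an edge of $F(T)$ onto the parallel edge of $T$. This happens at most $6g-3$ times. Each move is realized by an element of $\HH_0$ which is a uniform limit of homeomorphisms supported in discs. So each move has norm at most $C$.

We arrive at a system of disjoint arcs with no bigons. The sequence of edges of $T$ crossed by each arc is now determined by its isotopy class. Since the arcs are disjoint, so is the order of the crossings along each edge of $T$. These data are therefore the same as for the geodesic representative. Working first on the edges of $T$ and then in each triangle, we obtain a homeomorphism which preserves all cells of $T$ and carries our system to the geodesic one. Lemma~\ref{L:nu}(c) finishes the proof.
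\end{proof}

\begin{lem}\label{L:N}
\begin{enumerate}
\item[(a)] For all $F_1,F_2\in\HH$,
\[
N(F_1^{-1})\leq N(F_1)+C,\qquad N(F_1F_2)\leq N(F_1)+N(F_2)+C.
\]
\item[(b)] For all $F\in\HH_0$ we have $N(F)\leq\nu(F)\leq N(F)+C$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose $h_i\in\HH_0$ with $\nu(h_i)=N(F_i)$ such that $A_i=h_iF_i$ is geodesic. The geodesic triangulations $A_1(T)$ and $A_2(T)$ are in minimal position. Hence so are $T$ and $A_1^{-1}A_2(T)$. Lemma~\ref{L:bigons} with $e=0$ gives $h_3\in\HH_0$ with $\nu(h_3)\leq C$ such that
\[
h_3A_1^{-1}A_2=h_3\cdot\bigl(F_1^{-1}h_1^{-1}h_2F_1\bigr)\cdot F_1^{-1}F_2
\]
is geodesic. Therefore $N(F_1^{-1}F_2)\leq N(F_1)+N(F_2)+C$. Taking $F_2$ to be the identity gives the first inequality, and the second follows.

(b) For the lower bound on $\nu$, take $h=F^{-1}$ in the definition of $N$. For the upper bound, let $h\in\HH_0$ be such that $hF$ is geodesic. Then $hF$ is isotopic to the identity relative to $p$. For $g=1$ this holds because forgetting $p$ is an isomorphism of mapping class groups. Each isotopy class of arcs contains only one geodesic, so $hF$ preserves every oriented edge of $T$, and hence every face. Thus $\nu(hF)\leq C$ by Lemma~\ref{L:nu}(c).
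\end{proof}

\begin{lem}\label{L:bounded}
The function $N$ is bounded on each of the following subgroups of $\HH$, with a bound depending on the subgroup:
\begin{enumerate}
\item[(a)] the stabilizer of a cellular graph;
\item[(b)] the group of elements supported in $R$, where $R$ is a disjoint union of finitely many closed discs and essential annuli with $\partial R\cap P=\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
Lemma~\ref{L:nu}(c) applies to a subgroup of finite index in the stabilizer. So (a) follows from Lemma~\ref{L:N}.

For (b) we first treat Dehn twists. Let $\gamma$ be a simple closed geodesic in $\Sigma\setminus\{p\}$, meeting $T$ in $m$ points. Choose $h_0\in\HH_0$ fixing $p$ such that $T'=h_0(T)$ is a close parallel copy of $T$, meeting $T$ only at $p$. Choose a thin collar $(\mathbf R/\mathbf Z)\times[0,1]$ of $\gamma$ which each of $T,T'$ meets in $m$ segments of the form $\{\theta\}\times[0,1]$. Let $t(\theta,s)=(\theta+s,s)$ be the twist in this collar. Then $t^n(T')$ crosses $T$ exactly $|n|m^2$ times.

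Ivanov's inequality \cite[Lemma 4.2]{Iv} says that if $M$ is the product of the $n_j$-th powers of the Dehn twists about disjoint curves $\gamma_j$, then for simple closed curves $\alpha,\beta$,
\[
i(M\alpha,\beta)\geq\sum_j(|n_j|-2)\,i(\alpha,\gamma_j)\,i(\gamma_j,\beta)-i(\alpha,\beta).
\]
Remove a small cusp neighborhood from $\Sigma\setminus\{p\}$ and double the resulting surface. Apply the inequality to the double of $t^n$ and to the doubles of two edges $a,b$ of $T$, which have intersection number zero. It shows that the geodesic representative of $t^n(a)$ crosses $b$ at least $(|n|-2)\,\#(a\cap\gamma)\,\#(b\cap\gamma)$ times. Summing over $a$ and $b$ gives at least $(|n|-2)m^2$ crossings. So Lemma~\ref{L:bigons} applies to $t^nh_0$ with $e\leq2m^2$, and $N(t^n)$ is bounded independently of $n$. By Lemma~\ref{L:N}(a), the same holds for the powers of any fixed conjugate of $t$.

By Lemma~\ref{L:N}(a) we may now assume that $R$ is connected. If $R$ is a disc, an element of $\HH$ supported in $R$ lies in $\HH_0$ and has $\nu\leq1$. If $R$ is an annulus, its mapping class group relative to $\partial R\cup(R\cap P)$ is generated by twists $t_1,t_2$ about two disjoint curves parallel to the boundary components. We can take each $t_i$ to be conjugate in $\HH$ to a twist as above. Every element of $\HH$ supported in $R$ is then of the form $t_1^{n_1}t_2^{n_2}h$, where $h\in\HH_0$ is as in Lemma~\ref{L:nu}(d). Lemma~\ref{L:N} completes the proof.
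\end{proof}

In each $\HH$-orbit of cellular graphs fix one graph, called the \emph{model}. For each $n$ there are only finitely many models with at most $n$ edges. A \emph{frame} of a cellular graph $Y$ is an element of $\HH$ carrying its model onto $Y$. If $\phi$ is a frame of $Y$ and $F\in\HH$, then $F\phi$ is a frame of $F(Y)$. We say that $Y'$ \emph{refines} $Y$ if $Y\subset Y'$ and every vertex of $Y$ is a vertex of $Y'$.

\begin{lem}\label{L:frames}
Let $Y,Y'$ be cellular graphs with at most $n$ edges and with frames $\phi,\phi'$. If one of them refines the other, then $N(\phi^{-1}\phi')$ is bounded in terms of $g$ and $n$.
\end{lem}

\begin{proof}
By Lemma~\ref{L:N}(a) we may assume that $Y$ refines $Y'$. Then $\phi^{-1}(Y')$ is refined by a model with at most $n$ edges, so it belongs to a finite list of graphs. The map $\phi^{-1}\phi'$ carries the model of $Y'$ onto this graph. It therefore lies in one of finitely many cosets of stabilizers of models. Apply Lemmas~\ref{L:bounded}(a) and~\ref{L:N}(a).
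\end{proof}

\subsection{Adapted lengths and straight spines}

Fix $f\in\G$ with $f(P)=P$, and put $\lambda=\htop(f)+1$. For $t\in[0,1]$ and a piecewise smooth path $\sigma$, define
\[
\ell_t(\sigma)=\sum_{n\in\mathbf Z}e^{-\lambda|n-t|}\,|f^n\sigma|.
\]
This length is additive and independent of the parametrization, and
\begin{equation}\label{eq:lengths}
\ell_1(\sigma)=\ell_0(f\sigma),\qquad \ell_s(\sigma)\leq e^{\lambda|s-t|}\,\ell_t(\sigma).
\end{equation}
By \eqref{eq:yomdin} for $f$ and $f^{-1}$, the series converges uniformly on $C^\infty$-bounded families of paths. Hence $\ell_t(\sigma)$ is finite and depends continuously on $\sigma$ in the $C^\infty$-topology. This continuity is uniform over the subpaths of $\sigma$. Also, short Riemannian geodesic segments have uniformly small $\ell_t$-length.

Let $d_t(x,y)$ be the infimum of the $\ell_t$-lengths of paths from $x$ to $y$. By the above, $d_t$ is a continuous metric, and it dominates a multiple of the Riemannian distance. So the infimum $\rho_t$ of the $d_t$-diameters of non-contractible loops is positive.

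We call a graph \emph{$K$-straight} for $\ell_t$ if it is the union of at most $K$ piecewise regular smooth arcs, such that every subarc $\sigma$ of any of them, with endpoints $x$ and $y$, satisfies
\[
\ell_t(\sigma)\leq K\max\{d_t(x,y),\rho_t\}.
\]

\begin{lem}\label{L:spine}
For each $t$ there is a spine with at most $6g$ edges which is $6g$-straight for $\ell_t$.
\end{lem}

\begin{proof}
We drop the index $t$. Take the $1$-skeleton $\Delta$ of a smooth triangulation having $p$ as a vertex, and subdivide it so that all edges have length less than $\rho$. Join $p$ to each vertex $v$ of $\Delta$ by a path of length less than $d(p,v)+\rho$. After a small perturbation, the union of these paths and $\Delta$ is a finite graph. In this graph take a shortest-path tree rooted at $p$, and let $S$ be the union of its branches from $p$ to the vertices of $\Delta$. The branch to $v$ has length less than $d(p,v)+\rho$. By the triangle inequality, any subarc of a branch with endpoints $x,y$ has length less than $d(x,y)+\rho$.

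The graph $S\cup\Delta$ is cellular, and $S$ is a spanning tree of it. Its edges outside $S$ are subarcs of edges of $\Delta$. As long as there are at least two faces, delete an edge outside $S$ that borders two different faces. When one face remains, exactly $2g$ edges outside $S$ remain, by Euler's formula. Let $E$ be the union of these edges and of the paths in $S$ from $p$ to their endpoints. It is a spine, and it is the union of at most $6g$ arcs with the required property.

The only possible point of valence one in $E$ is $p$. Take as vertices $p$ and the points of valence at least three. Since $\chi(E)=1-2g$, there are at most $6g$ edges.
\end{proof}

\begin{prop}\label{P:chain}
There are an integer $k\leq\htop(f)+3$ and spines $E_0,\dots,E_k$, each with at most $6g$ edges, such that $E_k=f^{-1}(E_0)$ and, for $0\leq i<k$, the spines $E_i$ and $E_{i+1}$ meet in finitely many points and are both $63g$-straight for $\ell_{i/k}$.
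\end{prop}

\begin{proof}
Put $k=\lceil\lambda\rceil+1\geq2$. For $0\leq i<k$ let $E_i$ be the spine given by Lemma~\ref{L:spine} for $\ell_{i/k}$. By \eqref{eq:lengths}, $E_k=f^{-1}(E_0)$ is $6g$-straight for $\ell_1$.

For $i=1,\dots,k-1$ in turn, move $E_i$ by a generic $C^\infty$-small diffeomorphism fixing $P$. We can make it transverse to $E_{i-1}$ and $E_k$ away from $P$, with different tangent directions at $P$. These intersections are then finite. By the continuity of $\ell_{i/k}$ and $d_{i/k}$, a small enough perturbation leaves $E_i$ $7g$-straight.

Finally, $\ell_{i/k}$ and $\ell_{(i+1)/k}$ differ by a factor of at most $e^{\lambda/k}<3$. The same holds for the corresponding $d$ and $\rho$. So a graph which is $7g$-straight for one of these lengths is $63g$-straight for the other.
\end{proof}

\subsection{Comparison of straight spines}

In this subsection $E$ and $E'$ are spines with at most $6g$ edges, which meet in finitely many points and are $K$-straight for the same length $\ell=\ell_t$. We write $d=d_t$ and $\rho=\rho_t$. Here \emph{bounded} means bounded in terms of $g$ and $K$ only. In particular, the bounds do not depend on $f$. Let $Z=E\cup E'$, with the points of $E\cap E'$ included among its vertices.

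\subsubsection{Cutting into elementary pieces}

The \emph{hull} of a compact connected subsurface $Q\subset\Sigma$ is the union of $Q$ with those complementary components that are discs. If a boundary curve of $Q$ bounds a disc containing $Q$, the hull is this disc. Otherwise all boundary curves of the hull are essential, and its fundamental group maps isomorphically onto the image of $\pi_1(Q)$ in $\pi_1(\Sigma)$. For two disjoint subsurfaces, either the hulls are disjoint, or one hull lies in a complementary disc of the other subsurface.

Call a connected subset $W\subset Z$ \emph{elementary} if the image of $\pi_1(W)$ in $\pi_1(\Sigma)$ is cyclic, possibly trivial. Let $W$ be a compact connected subgraph of a subdivision of $Z$. If $W$ is elementary, the hull of its regular neighborhood is a disc or an essential annulus. If not, this hull is $\Sigma$ or has negative Euler characteristic. Pairwise disjoint non-elementary subgraphs have pairwise disjoint hulls, and no complementary component of their union is a disc. By additivity of the Euler characteristic, there are at most $2g$ such subgraphs.

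\begin{lem}\label{L:ball}
Let $x\in Z$ and $r\geq\rho$. There is a set $X\subset Z$ of bounded cardinality, containing no vertex, such that every component of $Z\setminus X$ meeting the ball $B(x,2r)$ has diameter less than $r$.
\end{lem}

\begin{proof}
The graph $Z$ is a union of at most $2K$ arcs as in the definition of straightness. On each arc, take the subarc between its first and last points in the closed ball of radius $4r$ about $x$. This subarc has length at most $8Kr$. So $Z\cap B(x,4r)$ is covered by subarcs of total length at most $16K^2r$.

Choose a maximal set of points $y_j\in Z\cap B(x,2r)$ at mutual distances at least $r/8$. Our subarcs can be divided into at most $2K(64K+1)$ pieces of length less than $r/8$. Each piece contains at most one $y_j$, so the number of points $y_j$ is bounded.

The function $u_j=d(y_j,\cdot)$ is $1$-Lipschitz along each arc with respect to $\ell$-arclength, and the set $\{u_j<r/4\}$ lies in $B(x,4r)$. The coarea inequality gives
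\[
\int_{r/8}^{r/4}\#\bigl(Z\cap u_j^{-1}(s)\bigr)\,ds\leq16K^2r.
\]
So there is $s_j\in(r/8,r/4)$ such that $Z\cap u_j^{-1}(s_j)$ has at most $256K^2$ points and contains no vertex. Let $X$ be the union of these sets.

A component of $Z\setminus X$ that meets $B(x,2r)$ contains a point with $u_j<r/8$ for some $j$. Being connected, it lies in $\{u_j<s_j\}$. Its diameter is thus at most $r/2$.
\end{proof}

\begin{prop}\label{P:cut}
There is a disjoint union $R\subset\Sigma$ of closed discs and essential annuli such that
\begin{enumerate}
\item[(a)] $E\cap E'$ lies in the interior of $R$;
\item[(b)] $\partial R\cap Z$ has bounded cardinality and contains no vertex of $Z$;
\item[(c)] every component of $\partial R$ meets both $E$ and $E'$.
\end{enumerate}
\end{prop}

\begin{proof}
We first find a set $X\subset Z$ of bounded cardinality, containing no vertex, such that all components of $Z\setminus X$ are elementary. Start with $X=\emptyset$, and repeat the following step as long as some component is non-elementary.

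Let $r$ be the infimum of the diameters of non-elementary compact connected subgraphs contained in $Z\setminus X$. Here we allow subgraphs of subdivisions. Then $r\geq\rho$. Choose such a subgraph $W$ of diameter less than $2r$, choose $x\in W$, and add to $X$ the set given by Lemma~\ref{L:ball}. Every component of the new $Z\setminus X$ that meets $B(x,2r)$ has diameter less than $r$, so it is elementary by the definition of $r$. The subgraphs chosen at later steps are therefore disjoint from $B(x,2r)$, and hence from $W$. Thus the chosen subgraphs are pairwise disjoint, and the process stops after at most $2g$ steps. This gives the required $X$.

Now delete from $Z$ a short open interval around each point of $X$. Take disjoint thin regular neighborhoods of the remaining components, whose boundaries cross $Z$ twice in each deleted interval and nowhere else. Their hulls are discs and essential annuli, any two of which are disjoint or nested. Let $R$ be the union of those maximal hulls that contain a point of $E\cap E'$. Then (a) and (b) hold.

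For (c), note that an essential curve meets every spine. Also, a disc which contains a point of a spine cannot contain the whole spine, so its boundary meets the spine.
\end{proof}

\subsubsection{Comparing the frames}

\begin{prop}\label{P:compare}
If $\phi$ and $\phi'$ are frames of $E$ and $E'$, then $N(\phi^{-1}\phi')$ is bounded in terms of $g$ and $K$.
\end{prop}

\begin{proof}
Let $R$ be given by Proposition~\ref{P:cut}, and put
\[
Y=E\cup\partial R,\qquad Y'=E'\cup\partial R.
\]
In all unions of graphs we keep the old vertices and add the intersection points as vertices. By (b) and (c), the graphs $Y$ and $Y'$ are cellular with boundedly many edges, and $R$ has boundedly many components.

We claim that there is $\tau\in\HH$, supported in $R$, such that $E\cap\tau(E')$ has bounded cardinality. Let $Q$ be a component of $R$. Mark on it the set $Q\cap P$ and the disjoint sets $E\cap\partial Q$ and $E'\cap\partial Q$. Up to homeomorphism there are only finitely many such marked surfaces. The graph $E\cap Q$ has boundedly many edges and cuts $Q$ into discs. For each marked surface, such graphs form finitely many orbits under the homeomorphisms fixing the boundary and the marked points pointwise. The same holds for $E'\cap Q$.

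For each of the finitely many marked surfaces, choose once and for all representatives of both kinds of orbits, so that each representative of the first kind meets each representative of the second kind in finitely many points. Let $\tau_1$ and $\tau_2$ be homeomorphisms of $Q$, fixing $\partial Q$ and $Q\cap P$, which carry $E\cap Q$ and $E'\cap Q$ to their representatives. Set $\tau=\tau_1^{-1}\tau_2$ on $Q$. Then $E\cap\tau(E')\cap Q$ has bounded cardinality. Do this on every component of $R$ and extend by the identity. By (a) there are no intersections outside $R$, and the claim follows.

Hence $Y''=E\cup\tau(E')\cup\partial R$ is a cellular graph with boundedly many edges. It refines both $Y$ and $\tau(Y')$. Let $\psi,\psi',\psi''$ be frames of $Y,Y',Y''$, and consider the sequence
\[
\phi,\quad\psi,\quad\psi'',\quad\tau\psi',\quad\psi',\quad\phi'.
\]
These are frames of $E,\ Y,\ Y'',\ \tau(Y'),\ Y',\ E'$, respectively. We check that $N(\alpha^{-1}\beta)$ is bounded for any two consecutive terms $\alpha,\beta$.

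For every pair except $(\tau\psi',\psi')$ this is Lemma~\ref{L:frames}. For the remaining pair, $\alpha^{-1}\beta=\psi'^{-1}\tau^{-1}\psi'$ is supported in $\psi'^{-1}(R)$. This subsurface is a union of closed faces of a model with boundedly many edges, so it belongs to a finite list depending only on $g$ and $K$. Lemma~\ref{L:bounded}(b) gives the bound. The proposition now follows from Lemma~\ref{L:N}(a).
\end{proof}

\subsection{End of the proof}

Let $f\in\G$. We first arrange that $f\in\HH_0$. For $g=1$ this holds already. For $g\geq2$ we have $\chi(\Sigma)\neq0$, so by Nielsen theory \cite{Ji} the map $f$ has a fixed point whose trajectory under an isotopy from the identity is contractible. By the Birman exact sequence, $f$ is isotopic to the identity relative to this point. Conjugation changes neither $\htop(f)$ nor $\|f\|_{\Frag}$, so we may assume that this point is $p$.

Let $E_0,\dots,E_k$ be given by Proposition~\ref{P:chain}. Choose frames $\phi_i$ of $E_i$ for $0\leq i<k$, and put $\phi_k=f^{-1}\phi_0$, which is a frame of $E_k$. Proposition~\ref{P:compare} with $K=63g$ gives $N(\phi_i^{-1}\phi_{i+1})\leq C$ for all $i$. Since
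\[
\phi_0^{-1}f^{-1}\phi_0=(\phi_0^{-1}\phi_1)(\phi_1^{-1}\phi_2)\cdots(\phi_{k-1}^{-1}\phi_k),
\]
Lemma~\ref{L:N}(a) yields $N(\phi_0^{-1}f^{-1}\phi_0)\leq Ck$. This element belongs to $\HH_0$, so by Lemma~\ref{L:N}(b),
\[
\nu(f)=\nu(\phi_0^{-1}f^{-1}\phi_0)\leq Ck+C.
\]
Finally, Lemma~\ref{L:nu}(b) and the inequality $k\leq\htop(f)+3$ give
\[
\|f\|_{\Frag}\leq C\,\bigl(1+\htop(f)\bigr).
\]
The statement about other norms follows because each of them is at most a constant multiple of $\|\cdot\|_{\Frag}$. This proves Theorem~\ref{T:main}.\qed

\end{document}
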